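\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Left-orderability of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

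{\bf Abstract.}
We prove that every Artin group is left-orderable. This was open even in spherical type, for $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$. In finite rank the order can be chosen to generalize the Dehornoy order of the braid group, and it well-orders the Artin monoid. As a consequence, group algebras of Artin groups have no zero divisors and only trivial units. We first reduce the problem to the pure Artin group, using a mapping class group and the Burau representation. We then order the pure group through a polynomial action, whose faithfulness is proved by a local-to-global argument over the spherical parabolic subgroups.

\tableofcontents

\section{Introduction}

Let $(W,S)$ be a Coxeter system and $A$ its Artin group, with standard generators $\sigma_s$, $s\in S$. We denote by $A^+$ the Artin monoid and by $P=\ker(A\to W)$ the pure Artin group. A group is \emph{left-orderable} if it carries a total order invariant under left multiplication. Dehornoy \cite{DEH} discovered that braid groups have this property, and it has been asked since then which other Artin groups do; see \cite[Chapter XVI]{DDRW}, \cite{MR}, and \cite{FG} for recent work.

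The known cases have two main origins. Some Artin groups are locally indicable, for instance the right-angled ones \cite{DT} and the even ones of FC type \cite{BMP}. Others embed in mapping class groups of surfaces with boundary, which are left-orderable \cite{RW,SW}; by \cite{PV,CRISP} this covers the spherical types $A_n$, $B_n$, $D_n$, $I_2(m)$ and $H_3$. Neither argument applies to $E_6$, $E_7$ and $E_8$. These groups are not locally indicable \cite{MR}, and their representations by Dehn twists are not faithful \cite{WAJ}. Mulholland and Rolfsen \cite{MR} reduced the spherical case to $E_8$, and Marin \cite{MARIN} proved that \emph{pure} Artin groups of spherical type are bi-orderable. To our knowledge the problem remained open for $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$. We solve it for all Coxeter systems.

\begin{theorem}\label{main:LO}
Every Artin group is left-orderable.
\end{theorem}

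The orders that we obtain keep two basic features of the Dehornoy order. Suppose that $S$ is finite, and number the generators $\sigma_1,\dots,\sigma_n$ in any way. An element is \emph{$\sigma$-positive} if, for some $k$, it is represented by a word in $\sigma_k,\sigma_{k+1}^{\pm1},\dots,\sigma_n^{\pm1}$ in which $\sigma_k$ occurs.

\begin{theorem}\label{main:positive}
If $S$ is finite, there is a left order on $A$ in which all $\sigma$-positive elements and all conjugates of the generators are greater than $1$. Its restriction to $A^+$ is a well-order.
\end{theorem}

For a braid group with its usual numbering this is Dehornoy's order, and the last assertion is Laver's theorem \cite{LAVER}. Left-orderable groups satisfy Kaplansky's conjectures on zero divisors and units (see \cite[Chapter 1]{CR}), so we get the following.

\begin{corollary}
For every Artin group $A$ and every field $k$, the algebra $kA$ has no zero divisors, and its units are the nonzero scalar multiples of the elements of $A$.
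\end{corollary}

The paper is arranged in this way. Section \ref{sect:prelim} collects what we need on orders and Artin monoids. In Section \ref{sect:reduction} we prove that $A$ is left-orderable as soon as $P$ is. Together with \cite{MARIN}, this short argument already settles the spherical case. In Section \ref{sect:action} we let $A$ act on sequences of elements of a pro-unipotent group, and we attach a support to each polynomial function on this space. In Section \ref{sect:connected} we use supports to prove that certain subsets of $A$ are connected. In Section \ref{sect:proofs} we deduce that the action is faithful when all Coxeter labels are finite, we order $P$, and we conclude. We also obtain there that the braid groups of the irreducible complex reflection groups are left-orderable, with five possible exceptions.

The method of Section \ref{sect:connected} has some resemblance to the work of Gonz\'alez-Meneses and Marin \cite{GMM} on parabolic subgroups of complex braid groups. They view a parabolic subgroup as the local fundamental group at a point of the orbit space. They control these subgroups through sets which are stable under a lattice operation of the Garside structure, hence connected by elementary steps, and they follow the support of an element along each step. In a general Artin group the lattice operations are only available locally. We therefore attach to each interior point of the Tits cone a coset of its local group, which is a spherical parabolic subgroup. We run a lattice argument inside this coset, and we use the convexity of a support function to pass from one point to the next.

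We close with the sources of our tools. The action of Section \ref{sect:action} is a variant of the braid group action on dual Poisson groups and Stokes data \cite{DKP,BOALCH}. It is a commutative counterpart of the action on bosonic extensions studied by Kashiwara, Kim, Oh and Park \cite{KKOP1}, who proved its faithfulness in finite type \cite{KKOP2}. Our supports are modelled on the description of Mirkovi\'c--Vilonen polytopes in \cite{BKK}. Reading divisibility in $A^+$ from an extreme degree is an idea found in \cite{BT}. The recent preprints \cite{OA1,OA2} prove the $K(\pi,1)$ conjecture and the parabolic intersection conjecture for all Artin groups of finite rank, and the first one suggested to us the use of heights on spherical cosets. The proofs below do not rely on the results of the papers quoted in this paragraph.

\section{Orders, Artin monoids and unfolding}\label{sect:prelim}

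In this section we fix notation and recall some standard facts. Unless otherwise stated, $S$ is finite. We write $m_{st}$ for the Coxeter labels.

\subsection{Left orders}

We refer to \cite{CR} for the following. Free groups and torsion-free abelian groups are left-orderable. So are subgroups and arbitrary direct products of left-orderable groups, and groups all of whose finitely generated subgroups are left-orderable. We shall often use the lexicographic construction.

\begin{lemma}\label{lem:lex}
Let $G=G_0\supset G_1\supset\cdots$ be subgroups with trivial intersection, each normal in the previous one, and let each $G_k/G_{k+1}$ be left-ordered. Then $G$ has a left order in which $g\in G_k\setminus G_{k+1}$ is positive if and only if its image in $G_k/G_{k+1}$ is.
\end{lemma}

\subsection{Closed subsets of an Artin group}

The monoid $A^+$ embeds in $A$ \cite{PARIS}. Two elements $p,p'\in A^+$ having a common right multiple have a least one, $p\vee p'$ \cite{BS}. For $s\ne t$, the element $\sigma_s\vee\sigma_t$ exists if and only if $m_{st}<\infty$, and it is then the alternating product of length $m_{st}$.

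For $T\subset S$, the subgroup $A_T$ generated by the $\sigma_s$, $s\in T$, is the Artin group of $(W_T,T)$ \cite{VDL}. We call $T$, and the cosets $gA_T$, \emph{spherical} if $W_T$ is finite. In that case any two elements of $A_T^+$ have a least common multiple, which lies in $A_T^+$, and every element of $A_T$ has the form $p^{-1}p'$ with $p,p'\in A_T^+$ \cite{BS}.

Paths and connectedness in $A$ refer to the Cayley graph, whose edges join $g$ to $g\sigma_s$.

\begin{definition}
A subset $I\subset A$ is \emph{closed} if:
\begin{enumerate}
\item $g\sigma_s\in I$ implies $g\in I$;
\item if $g\sigma_s,g\sigma_t\in I$ and $m_{st}<\infty$, then $g(\sigma_s\vee\sigma_t)\in I$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:join}
Let $I$ be closed.
\begin{enumerate}
\item If $gp,gp'\in I$, where $p,p'\in A^+$ have a common right multiple, then $g(p\vee p')\in I$.
\item If $g,g'\in I$ lie in a spherical coset $gA_T$, there are $p,p'\in A_T^+$ with $gp=g'p'\in I$. In particular $I\cap gA_T$ is connected.
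\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on the length of $p\vee p'$. We may assume that $p$ and $p'$ begin with generators $a$ and $a'$. Then $g(a\vee a')\in I$. The induction hypothesis, applied at $ga$ to $a^{-1}p$ and $a^{-1}(a\vee a')$, gives $g(p\vee a')\in I$. Applied at $ga'$ to $a'^{-1}(p\vee a')$ and $a'^{-1}p'$, it gives $g(p\vee p')\in I$. For (2), write $g=g_0q$ and $g'=g_0q'$ with $q,q'\in A_T^+$, and consider $g_0(q\vee q')$.
\end{proof}

\subsection{Unfolding}\label{sect:unfolding}

Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and bilinear form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$, where $m_{ss}=1$. The group $W$ acts faithfully on $V$ by $s v=v-(v,\alpha_s)\alpha_s$ \cite{BOU}. We put $\alpha_s^\vee=(\alpha_s,\cdot)\in V^*$ and
$$C=\{\lambda\in V^*;\ \lambda(\alpha_s)\ge0\text{ for all }s\in S\}.$$

We relate $A$ to a simply laced Artin group by a well-known construction \cite{LUSZTIG,CRISP,CP}. For finite $m\geq 2$, let $L_m$ be the path with vertices $1,\dots,m-1$, the vertex $a$ having weight $\sin(\pi a/m)$. Let $L_\infty$ be a cycle of length $4$, with all weights equal to $1$. In each $L_m$, the weights of the neighbours of a vertex add up to $2\cos(\pi/m)$ times its own weight.

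Let $L$ be the product of the vertex sets of the $L_m$, where $m$ runs over the values of $m_{st}$ for $s\ne t$. Let $\Gamma$ be the graph with vertex set $S\times L$ in which $(s,a)$ and $(t,a')$ are adjacent when $s\neq t$, the $m_{st}$-coordinates of $a$ and $a'$ are adjacent, and their other coordinates agree. This graph is bipartite, since every $L_m$ is. The vertices in $[s]=\{s\}\times L$ are pairwise non-adjacent. For $i=(s,a)$, let $c_i>0$ be the product of the weights of the coordinates of $a$.

Let $\tilde A$ be the simply laced Artin group of $\Gamma$, with generators $\tilde\sigma_i$. If $s\neq t$ and $m=m_{st}<\infty$, the subgraph on $[s]\cup[t]$ is a disjoint union of diagrams of type $A_{m-1}$, whose Coxeter number is $m$. Both alternating products of length $m$ of $\prod_{i\in[s]}\tilde\sigma_i$ and $\prod_{i\in[t]}\tilde\sigma_i$ therefore equal the Garside element of this subgraph \cite[\S5]{BS}. So $\sigma_s\mapsto\prod_{i\in[s]}\tilde\sigma_i$ defines a homomorphism $A\to\tilde A$, and it preserves the least common multiple of two generators. It maps $P$ into the pure Artin group $\tilde P$ of $\Gamma$.

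Let $\Lambda=\bigoplus_i\Z\alpha_i$ be the root lattice of $\Gamma$, with $(\alpha_i,\alpha_i)=2$, and let $s_i$ be its simple reflections. We put $\Lambda_+=\sum_i\N\alpha_i$ and $\Lambda_s=\sum_{i\in[s]}\N\alpha_i$. The group $W$ acts on $\Lambda$, with $s$ acting as $\prod_{i\in[s]}s_i$. Define $\pr:\Lambda\to V$ by $\pr(\alpha_i)=c_i\alpha_s$ for $i\in[s]$. The property of the weights gives
\begin{equation}\label{eq:pr}
(\pr\nu,\alpha_s)=\sum_{i\in[s]}c_i\,(\nu,\alpha_i)\qquad(\nu\in\Lambda).
\end{equation}
Hence $\pr$ is $W$-equivariant. Its image spans $V$, so $W$ acts faithfully on $\Lambda$. For $\lambda\in V^*$ and $\nu\in\Lambda$ we write $\lambda(\nu)$ instead of $\lambda(\pr\nu)$.

\section{Reduction to the pure Artin group}\label{sect:reduction}

The aim of this section is the following statement.

\begin{proposition}\label{prop:reduction}
If $P$ is left-orderable, then $A$ has a left order with the properties of Theorem \ref{main:positive}.
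\end{proposition}

The representation of $A$ by Dehn twists has a left-orderable image, but we do not know that its kernel lies in $P$. The Burau representation will bridge the gap, because it specializes both to the action on the homology of the surface and to the action of $W$ on $\Lambda$.

\subsection{The action on a surface}

Colour the vertices of $\Gamma$ black and white, adjacent vertices having different colours. Take an annulus for each vertex $i$, with oriented core $a_i$. Plumb these annuli along disjoint squares, one for each edge, to get a compact oriented surface $\Sigma$, possibly disconnected. We do this so that $\langle a_i,a_j\rangle=1$ whenever $i$ is black and adjacent to $j$. Here the sign of the intersection form is such that the right Dehn twist $D_i$ along $a_i$ acts on homology by $x\mapsto x+\langle a_i,x\rangle a_i$.

The assignment $\tilde\sigma_i\mapsto D_i$ respects the braid relations \cite{PV,CP}. We get a homomorphism $\rho:A\to\Mod(\Sigma)$, where mapping classes fix the boundary pointwise. The classes of the $a_i$ are linearly independent in $H_1(\Sigma,\Z)$, since each $a_i$ is crossed once by an arc which misses the other cores.

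We use the following facts \cite{RW,SW,HKM}. The isotopy classes, relative to the endpoints, of oriented arcs starting at a given boundary point are totally ordered by the relation ``to be on the right of'', and $\Mod(\Sigma)$ preserves this order. A right Dehn twist $D$ satisfies $D\gamma\ge\gamma$ for every arc $\gamma$. A mapping class is trivial if it fixes each member of a family of arcs which cuts $\Sigma$ into discs.

Write $S=\{1,\dots,n\}$. For $k\le n$, let $\gamma_k$ be an arc which crosses once a single core, indexed by a vertex of $[k]$. Let $\gamma_{n+1},\dots,\gamma_N$ cut $\Sigma$ into discs. We declare a mapping class positive if it sends to the right the first $\gamma_k$ that it moves. This defines a left order on $\Mod(\Sigma)$.

\begin{lemma}\label{lem:positive}
If $g\in A$ is $\sigma$-positive, or is conjugate to a generator, then $\rho(g)>1$.
\end{lemma}

\begin{proof}
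The generator $\sigma_l$ fixes $\gamma_k$ if $k\le n$ and $k\ne l$. It moves $\gamma_l$, since $\sigma_l\gamma_l$ and $\gamma_l$ differ by the homology class of a core. So $\sigma_l\gamma_l>\gamma_l$. Let $g$ be a word in $\sigma_l,\sigma_{l+1}^{\pm1},\dots,\sigma_n^{\pm1}$ in which $\sigma_l$ occurs. It fixes $\gamma_k$ for $k<l$. Each of its letters preserves the order and moves $\gamma_l$ weakly to the right, one of them strictly, so $g\gamma_l>\gamma_l$. Finally, a conjugate of a generator acts as a nontrivial product of right Dehn twists. It moves some $\gamma_k$, and moves none to the left.
\end{proof}

\subsection{The Burau representation}

We define endomorphisms $E_i$ of $\Lambda\otimes\Z[q^{\pm1}]$ by
$$
E_i\alpha_j=\begin{cases}(q-1)\alpha_i&\text{if }j=i,\\ \alpha_i&\text{if $i$ is black and adjacent to $j$},\\ -q\alpha_i&\text{if $i$ is white and adjacent to $j$},\\0&\text{otherwise.}\end{cases}
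$$
We have $E_i^2=(q-1)E_i$ and $\det(1+E_i)=q$. For $i\neq j$, we have $E_iE_j=0$ if $i,j$ are not adjacent, and $E_iE_jE_i=-qE_i$ if they are. In the second case
$$(1+E_i)(1+E_j)(1+E_i)=1+E_i+E_j+E_iE_j+E_jE_i$$
is symmetric in $i$ and $j$. So $\tilde\sigma_i\mapsto1+E_i$ defines a representation of $\tilde A$, a version of the generalized Burau representation. Let $\theta$ be its pullback to $A$. At $q=1$ it is the action of $A$, through $\rho$, on the span of the $a_i$ in $H_1(\Sigma,\Z)$. At $q=-1$ it is the action of $A$, through $W$, on $\Lambda$.

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Consider the chain
$$A\ \supset\ \ker\rho\ \supset\ \ker\rho\cap\ker\theta\ \supset\ 1.$$
The first quotient embeds in $\Mod(\Sigma)$, and we order it as above. The second one embeds in $G_1$, where $G_k$ is the group of invertible matrices congruent to $1$ modulo $(q-1)^k$. For $k\ge1$ the quotient $G_k/G_{k+1}$ embeds in an additive group of integer matrices, and $\bigcap_kG_k=1$. So $G_1$ is left-orderable by Lemma \ref{lem:lex}. Setting $q=-1$ shows that $\ker\theta\subset P$, so $\ker\rho\cap\ker\theta$ is left-orderable by hypothesis.

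Lemma \ref{lem:lex} now gives a left order on $A$, and Lemma \ref{lem:positive} gives its positivity properties. Since $g'^{-1}\sigma_sg'>1$, we have $g\sigma_sg'>gg'$ for all $g,g'\in A$. Thus inserting letters in a positive word increases its value. By Higman's lemma \cite{HIGMAN}, in any infinite sequence of positive words some term is a subsequence of a later one. Hence $A^+$ contains no infinite decreasing sequence.
\end{proof}

\section{An action by polynomial automorphisms}\label{sect:action}

In this section we define the action which will serve to order $P$, and we study the effect of one generator on the support of a polynomial.

\subsection{Definition of the action}

Let $\mathfrak g$ be the complex Kac--Moody algebra of $\Gamma$, with Chevalley generators $e_i,f_i$ and positive part $\n=\bigoplus_\nu\n_\nu$. We use the following facts \cite[Chapter 3]{KAC}. The $\mathfrak{sl}_2$ of each vertex $i$ acts locally finitely on $\mathfrak g$, and integrates to an action of $\mathrm{SL}_2(\C)$. The automorphisms $\tau_i=\exp(\mathrm{ad}\,e_i)\exp(-\mathrm{ad}f_i)\exp(\mathrm{ad}\,e_i)$ satisfy the braid relations of $\Gamma$. Moreover $\tau_i\mathfrak g_\nu=\mathfrak g_{s_i\nu}$, and $\tau_i^2$ acts on $\mathfrak g_\nu$ by $(-1)^{(\nu,\alpha_i)}$. If $i\ne j$ are not adjacent, then $\tau_ie_j=e_j$. If they are adjacent, a computation in $\mathfrak{sl}_3$ gives
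\begin{equation}\label{eq:tau}
\tau_ie_j=[e_i,e_j],\qquad\tau_i^{-1}e_j=[e_j,e_i],\qquad\tau_j\tau_ie_j=e_i.
\end{equation}

Let $U$ be the group $\prod_\nu\n_\nu$, with the Baker--Campbell--Hausdorff product. Its algebra of polynomial functions $\C[U]$ is the symmetric algebra of $\bigoplus_\nu\n_\nu^*$. We grade it by $\Lambda_+$, giving \emph{weight} $\nu$ to $\n_\nu^*$. The product of $U$ respects this grading.

For a set $X$ of vertices we have $U=U_X\ltimes U^X$, where $U_X$ corresponds to the roots supported in $X$, and $U^X$ to the other ones. For $i\in X$, the group $\mathrm{SL}_2(\C)$ of $i$ acts on $U^X$ by automorphisms, and locally finitely on $\C[U^X]$. We write $U_i=\{x_i(t);\ t\in\C\}$, where $x_i(t)=\exp(te_i)$. For $s\in S$ we abbreviate $U_{[s]}$ and $U^{[s]}$ to $U_s$ and $U^s$, and we put $\tau_s=\prod_{i\in[s]}\tau_i$ and $G_s=\prod_{i\in[s]}\mathrm{SL}_2(\C)$.

We call $u_k$ the $k$-th \emph{layer} of a sequence $u=(u_k)\in U^\Z$. Define $\beta_i:U^\Z\to U^\Z$ by
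$$\beta_i(u)_k=\tau_i(v_k)\,x_i(t_{k-1}),\qquad\text{where } u_k=x_i(t_k)\,v_k,\quad v_k\in U^i.$$
This is a polynomial bijection with polynomial inverse.

\begin{proposition}\label{prop:action}
The maps $\beta_i$ define a right action of $\tilde A$, hence of $A$, on $U^\Z$.
\end{proposition}

\begin{proof}
Let $i\ne j$, and write $u_k=y_kv_k$ with $y_k\in U_{\{i,j\}}$ and $v_k\in U^{\{i,j\}}$. If $i,j$ are not adjacent, then
\begin{equation}\label{eq:two}
\beta_j\beta_i(u)_k=\tau_j\tau_i(v_k)\,y_{k-1}.
\end{equation}
If they are adjacent, write $y_k=x_i(a_k)\exp(b_k[e_j,e_i])\,x_j(d_k)$. By \eqref{eq:tau}, applying $\beta_i$, $\beta_j$ and $\beta_i$ removes these three factors in turn, and
\begin{equation}\label{eq:three}
\beta_i\beta_j\beta_i(u)_k=\tau_i\tau_j\tau_i(v_k)\,x_j(a_{k-1})\exp(b_{k-1}[e_i,e_j])\,x_i(d_{k-1})=\tau_i\tau_j\tau_i(v_k)\,\omega(y_{k-1}),
\end{equation}
where $\omega$ is the automorphism of $U_{\{i,j\}}$ exchanging $e_i$ and $e_j$. Both formulas are symmetric in $i$ and $j$.
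\end{proof}

As in \eqref{eq:two}, the generator $\sigma_s$ acts by
\begin{equation}\label{eq:sigma}
(u\cdot\sigma_s)_k=\tau_s(v_k)\,x_{k-1},\qquad\text{where }u_k=x_kv_k,\quad x_k\in U_s,\ v_k\in U^s.
\end{equation}

Let $R$ be the algebra of polynomial functions on $U^\Z$; each of them involves finitely many coordinates. We put $f^g(u)=f(u\cdot g^{-1})$. For $b\in\Z$, let $R_b\subset R$ consist of the functions which depend only on the layers $k\le b$.

We fix $b$. For $y\in U$, let $y*u$ be the sequence obtained from $u$ by replacing $u_b$ with $yu_b$. Given a subgroup $H\subset U$, we say that $f\in R_b$ is \emph{$H$-invariant} if $f(y*u)=f(u)$ for all $y\in H$. By \eqref{eq:sigma}, the layers $k\le b$ of $u\cdot\sigma_s$ carry the same information as $v_b$ together with the layers $k<b$ of $u$. Hence
\begin{equation}\label{eq:up}
f^{\sigma_s}\in R_b\iff f\in R_b\text{ and $f$ is $U_s$-invariant.}
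\end{equation}

\begin{proposition}\label{prop:closed}
For every $f\in R$, the set $I_b(f)=\{g\in A;\ f^g\in R_b\}$ is closed.
\end{proposition}

\begin{proof}
Let $\tilde I$ be the corresponding subset of $\tilde A$. The equivalence \eqref{eq:up} also holds for $\tilde\sigma_i$ and $U_i$, so $\tilde I$ satisfies condition (1). If $g\tilde\sigma_i,g\tilde\sigma_j\in\tilde I$, then $f^g$ is invariant under $U_i$ and $U_j$, which generate $U_{\{i,j\}}$. By \eqref{eq:two} and \eqref{eq:three} we get $g(\tilde\sigma_i\vee\tilde\sigma_j)\in\tilde I$. So $\tilde I$ is closed. Its preimage $I_b(f)$ is closed by Lemma \ref{lem:join} (1), because $A\to\tilde A$ preserves positivity and the least common multiple of two generators.
\end{proof}

\subsection{The support of a polynomial}

\begin{definition}
Let $f\in R_b$ be nonzero. Its \emph{support} $\Supp(f)\subset\Lambda_+$ is the set of weights occurring in the functions $y\mapsto f(y*u)$ on $U$, for $u\in U^\Z$. Its \emph{support function} is
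$$h_f(\lambda)=\max\{\lambda(\nu);\ \nu\in\Supp(f)\}\qquad(\lambda\in V^*).$$
\end{definition}

The support is finite and contains $0$. It equals $\{0\}$ if and only if $f\in R_{b-1}$. The function $h_f$ is convex and nonnegative.

\begin{proposition}\label{prop:step}
Let $f\in R_b$ be nonzero and $U_s$-invariant, and let $f'=f^{\sigma_s}$. If $\lambda(\alpha_s)\ge0$, then
$$h_{f'}(s\lambda)=h_f(\lambda)\le h_f(s\lambda).$$
\end{proposition}

\begin{proof}
In this proof $x$ ranges over $U_s$ and $y$ over $U^s$. Conjugation by $x$ acts on $\C[U^s]$ as the exponential of a combination of the $e_i$, $i\in[s]$, and $e_i$ sends the weight $\nu$ to $\nu-\alpha_i$.

Let $\Pi$ be the set of weights occurring in the functions $y\mapsto f'(y*u)$ on $U^s$. Since $f'(yx*u)=f'(y*(x*u))$, we have
$$\Pi\subset\Supp(f')\subset\Pi+\Lambda_s.$$
As $s\lambda\le0$ on $\Lambda_s$, the number $h_{f'}(s\lambda)$ is the maximum of $\lambda$ on $s\Pi$.

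Let $E\subset\C[U^s]$ be spanned by the homogeneous components of the functions $y\mapsto f(y*u)$. Since $f(xy*u)=f(y*u)$, the set of weights of $E$ is $\Supp(f)$. By \eqref{eq:sigma},
$$f(y*u)=f'\bigl(\tau_s(x_b^{-1}yx_b)*(u\cdot\sigma_s)\bigr).$$
Here $x_b$ and the layers $k\le b$ of $u\cdot\sigma_s$ can be prescribed independently. Taking first $x_b=1$, and then $x_b$ arbitrary, we get
$$s\Pi\subset\Supp(f)\subset s\Pi-\Lambda_s.$$
As $\lambda\ge0$ on $\Lambda_s$, the number $h_f(\lambda)$ is also the maximum of $\lambda$ on $s\Pi$. This proves the equality.

We have $f(x^{-1}yx*u)=f(y*(x*u))$, so $E$ is stable under the $e_i$, $i\in[s]$. If $(\nu,\alpha_i)=l>0$, then $e_i^l$ is injective on the functions of weight $\nu$, by the representation theory of $\mathfrak{sl}_2$. So if $\nu\in\Supp(f)$, then $\Supp(f)$ contains
$$\nu'=\nu-\sum_{i\in[s]}\max\bigl((\nu,\alpha_i),0\bigr)\alpha_i.$$
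Since $s\nu'\in\nu+\Lambda_s$, we obtain $h_f(s\lambda)\ge\lambda(s\nu')\ge\lambda(\nu)$. This proves the inequality.
\end{proof}

We shall need a complement in the degenerate case where $h_f$ is constant across a wall.

\begin{proposition}\label{prop:flat}
Let $s\ne t$, and let $o\in C$ satisfy $o(\alpha_s)=o(\alpha_t)=0$. Let $f\ne0$ be such that $f^{\sigma_s^l\sigma_t}\in R_b$ for some $l\ge1$. Suppose that $h_f(o+\eps\alpha_s^\vee)=h_f(o)$ for all real $\eps$ close to $0$. Then $h_f(t\lambda)\le h_f(\lambda)$ for all $\lambda$ close to $o$ such that $\lambda(\alpha_t)\le0$.
\end{proposition}

\begin{proof}
By \eqref{eq:up}, the function $f$ lies in $R_b$ and is $U_s$-invariant, and $f^{\sigma_s^l}$ is $U_t$-invariant. Grade $R$ by giving degree $o(\nu)\geq 0$ to the functions of $u_b$ of weight $\nu$, and degree $0$ to the other layers. This grading is preserved by $\sigma_s$, and by $u\mapsto y*u$ for $y$ in $U_s$ or $U_t$. Let $\psi$ be the component of $f$ of highest degree, say $d$. Then $\psi$ is $U_s$-invariant, and $\psi'=\psi^{\sigma_s^l}$ is $U_t$-invariant.

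The terms of $f(y*u)$ have degree at most $d$ in $y$. Those of degree $d$ come from $\psi$, and some of them are nonzero, as one sees by taking $u_b=1$. So $o$ attains its maximum $d$ on $\Supp(f)$ and on $\Supp(\psi)$ along the same set $\Pi$, and $h_f=h_\psi$ near $o$. By Proposition \ref{prop:step}, it suffices to prove that $\psi$ is $U_t$-invariant.

The hypothesis on $h_f$ says that $(\pr\nu,\alpha_s)=0$ for all $\nu\in\Pi$. Let $E\subset\C[U^s]$ be spanned by the homogeneous components of the functions $y\mapsto\psi(y*u)$, where $u_b\in U_s$. As before, $E$ is stable under the $e_i$, $i\in[s]$. Its weights belong to $\Pi$. Since $e_i$ changes the value of $(\pr\nu,\alpha_s)$, it kills $E$. Hence every weight $\nu$ of $E$ satisfies $(\nu,\alpha_i)\le0$ for all $i\in[s]$, and by \eqref{eq:pr} all these numbers vanish. Therefore $G_s$ acts trivially on $E$.

Use the coordinates of \eqref{eq:sigma}, and let $\zeta$ be the collection of all of them except $v=v_b$. We have shown that each function $\psi(\cdot,\zeta)$ is fixed by $G_s$. Now $\sigma_s$ replaces $(x_k,v_k)$ with $(x_{k-1},x_{k-1}^{-1}\tau_s(v_k)x_{k-1})$. So it moves $v$ by an element of $G_s$, and it acts on $\zeta$ by a bijection which does not involve $v$. It follows that the functions $\psi'(\cdot,\zeta)$ are the functions $\psi(\cdot,\zeta)$, up to reindexing.

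Let $\chi$ be $\psi$ or $\psi'$, and let $y\in U_t\subset U^s$. The map $u\mapsto y*u$ fixes $\zeta$ and replaces $v$ with $x_b^{-1}yx_bv$. Moreover
$$\chi(x_b^{-1}yx_bv,\zeta)=\chi(y\,x_bvx_b^{-1},\zeta),\qquad\chi(v,\zeta)=\chi(x_bvx_b^{-1},\zeta).$$
So $\chi$ is $U_t$-invariant if and only if all the functions $\chi(\cdot,\zeta)$ are invariant under left translation by $U_t$. This holds for $\psi'$, hence for $\psi$.
\end{proof}

\subsection{The image of the pure Artin group}

\begin{proposition}\label{prop:image}
The image of $P$ in $\mathrm{Aut}(R)$ is left-orderable.
\end{proposition}

\begin{proof}
We prove this for the image $H$ of $\tilde P$. The constant sequence $(1)_k$ is fixed by $\tilde A$; let $\m\subset R$ be its ideal. For $l\ge1$, let $H_l\subset H$ be the subgroup acting trivially on $R/\m^{l+1}$. The intersection of the $H_l$ is trivial. The map $g\mapsto(f\mapsto f^g-f)$ embeds $H_l/H_{l+1}$ in the vector space $\mathrm{Hom}(\m,\m^{l+1}/\m^{l+2})$. By Lemma \ref{lem:lex}, it remains to consider $H/H_1$, which acts faithfully on $\m/\m^2$.

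We have $\m/\m^2=\bigoplus_\nu M_\nu$, where $M_\nu=\n_\nu^*\otimes\C[z^{\pm1}]$ and $z$ raises the index of the layer by one. The generator $\tilde\sigma_i$ commutes with $z$. It acts on $M_{\alpha_i}$ as $z$, and on the sum of the other $M_\nu$ through $\tau_i$. For a positive real root $\gamma$, let $\delta_\gamma$ be the operator equal to $z^2$ on $M_\gamma$, and to $(-1)^{(\nu,\gamma)}$ on $M_\nu$ for $\nu\ne\gamma$. Then $\tilde\sigma_i^2$ acts as $\delta_{\alpha_i}$, and $\tilde\sigma_i$ conjugates $\delta_\gamma$ to $\delta_{\gamma'}$, where $\gamma'$ is the positive root among $\pm s_i\gamma$. Since $\tilde P$ is the normal closure of the $\tilde\sigma_i^2$, the group $H/H_1$ is generated by the $\delta_\gamma$. These operators commute, and the exponents of $z$ show that they are independent. So $H/H_1$ is free abelian.
\end{proof}

\section{Local cosets and connectedness}\label{sect:connected}

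This section is devoted to the proof of the following result.

\begin{theorem}\label{theo:connected}
For every nonzero $f\in R$ and every $b\in\Z$, the set $I_b(f)$ is connected or empty.
\end{theorem}

We fix $f$ and $b$, and write $I=I_b(f)$. For $g\in I$ we write $h_g$ for the support function of $f^g$. By \eqref{eq:up} and Proposition \ref{prop:step},
\begin{equation}\label{eq:fold}
h_{g\sigma_s}(s\lambda)=h_g(\lambda)\le h_g(s\lambda)\qquad\text{whenever }g\sigma_s\in I\text{ and }\lambda(\alpha_s)\ge0.
\end{equation}

\subsection{Local cosets}

Recall from \cite[Chapter V, \S4]{BOU} that the Tits cone $WC$ is convex and has $C$ as a strict fundamental domain. The \emph{type} of $\lambda\in wC$ is the set $T$ of all $s\in S$ such that $(w^{-1}\lambda)(\alpha_s)=0$, and the stabilizer of $w^{-1}\lambda$ is $W_T$. If $w=s_1\cdots s_l$ is reduced, we put $\hat w=\sigma_{s_1}^{-1}\cdots\sigma_{s_l}^{-1}$. This element depends only on $w$, and $g\hat w\in I$ for all $g\in I$.

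\begin{definition}
Let $g\in A$, and let $\lambda\in wC$ have spherical type $T$. The \emph{local coset} of $g$ at $\lambda$ is $\Loc(g,\lambda)=g\hat wA_T$.
\end{definition}

This does not depend on the choice of $w$. Indeed $\lambda$ determines $wW_T$, and each element of this coset is the product of its shortest element by an element of $W_T$, with lengths adding up.

For spherical $T$ we put
$$O_T=\{\lambda\in V^*;\ (w\lambda)(\alpha_s)>0\text{ for all }w\in W_T,\ s\notin T\}.$$
This set is open, convex and $W_T$-invariant. It is the $W_T$-orbit of the set of points of $C$ whose type is contained in $T$. Its $W_T$-fixed points are the points of $C$ of type $T$, and its other points have strictly smaller type.

\begin{lemma}\label{lem:local}
Let $g\in I$, and let $\lambda$ have spherical type $T$.
\begin{enumerate}
\item If $\lambda(\alpha_s)\ge0$, then $\Loc(g\sigma_s,s\lambda)=\Loc(g,\lambda)$.
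\item If $\lambda\in wC$ and $v$ is a prefix of a reduced word for $w$, then $h_{g\hat v}(v^{-1}\lambda)=h_g(\lambda)$ and $\Loc(g\hat v,v^{-1}\lambda)=\Loc(g,\lambda)$.
\item If $\lambda'$ is close enough to $\lambda$, there is $w$ such that $\lambda,\lambda'\in wC$ and $w^{-1}\lambda'\in O_T$. In particular $\Loc(g,\lambda')\subset\Loc(g,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we can choose $w$ with $\lambda\in wC$ and $\ell(sw)>\ell(w)$, and then $\widehat{sw}=\sigma_s^{-1}\hat w$. For (2), if the word begins with $s$, then $(s\lambda)(\alpha_s)\ge0$. We apply (1) and \eqref{eq:fold} to $(g\sigma_s^{-1},s\lambda)$, and iterate. For (3), if $\lambda\in w_1C$, the neighbourhood $w_1O_T$ works, with $w\in w_1W_T$.
\end{proof}

\subsection{Heights}

Let $X\subset S$ be non-spherical. The Gram matrix of $(\alpha_s)_{s\in X}$ is not positive definite. By the Perron--Frobenius theorem, its least eigenvalue has an eigenvector with nonnegative coordinates. This gives a nonzero $\eta_X\in\sum_{s\in X}\R_{\ge0}\alpha_s$ such that $(\eta_X,\alpha_s)\le0$ for all $s\in S$. By induction on the length of $w$, the vector $w\eta_X-\eta_X$ has nonnegative coordinates. We put
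$$K=\{\lambda\in WC;\ \lambda(w\eta_X)\ge1\text{ for all $w\in W$ and all non-spherical }X\}.$$
This set is convex and $W$-invariant. Its intersection with $C$ is the nonempty polyhedron defined in $C$ by the inequalities $\lambda(\eta_X)\ge1$. In particular every point of $K$ has spherical type. We define the \emph{height} of $g\in I$ as
$$\mu(g)=\inf_{\lambda\in K}h_g(\lambda)\ \geq 0.$$

\begin{lemma}\label{lem:height}
This infimum is attained, and the set of heights is a well-ordered subset of $\R$. If $g\sigma_s\in I$, then $\mu(g\sigma_s)\le\mu(g)$.
\end{lemma}

\begin{proof}
For a nonempty finite set $\Pi\subset\Lambda_+$, let $m(\Pi)$ be the minimum of $\max_{\nu\in\Pi}\lambda(\nu)$ for $\lambda\in K\cap C$. It exists, being the value of a linear program which is bounded below. Consider an infinite sequence $(\Pi_k)$ of such sets. The componentwise order on $\Lambda_+$ is a well-quasi-order. By Higman's lemma \cite{HIGMAN}, there are $k<l$ such that each element of $\Pi_k$ lies below some element of $\Pi_l$, and then $m(\Pi_k)\le m(\Pi_l)$. So the numbers $m(\Pi)$ form a well-ordered set.

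By Lemma \ref{lem:local} (2), the minimum of $h_g$ on $K\cap wC$ is $m(\Supp(f^{g\hat w}))$. The first two assertions follow. If $g\sigma_s\in I$, the inequality in \eqref{eq:fold} shows that $\mu(g)$ is attained at some $\lambda$ with $\lambda(\alpha_s)\ge0$, and the equality gives $h_{g\sigma_s}(s\lambda)=\mu(g)$.
\end{proof}

\subsection{Lowering a path}

We now fix $r\ge0$. We put
$$J=\{g\in I;\ \mu(g)<r\}\quad\text{if }r>0,\qquad J=I_{b-1}(f)\quad\text{if }r=0.$$
The intersection of $J$ with a spherical coset is connected or empty. This follows from Lemma \ref{lem:join} (2), together with the last assertion of Lemma \ref{lem:height} when $r>0$.

For $g\in I$, consider the convex set $Z_g=\{\lambda\in K;\ h_g(\lambda)\le r\}$. For $\lambda\in Z_g$, let $\kappa(g,\lambda)$ be the connected component of $J$ which meets $\Loc(g,\lambda)$. If there is none, we put $\kappa(g,\lambda)=\varnothing$.

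\begin{lemma}\label{lem:easy}
Let $g\in I$ and $\lambda\in Z_g$.
\begin{enumerate}
\item If $r>0$ and $g\in J$, then $\kapp a(g,\lambda)$ is the component of $g$.
\item If $r=0$, then $\kappa(g,\lambda)\ne\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By convexity, there is $\lambda'\in K$ arbitrarily close to $\lambda$ with $h_g(\lambda')<r$. Choose $w$ with $\lambda,\lambda'\in wC$. By Lemma \ref{lem:local} (2) applied to $\lambda'$, a reduced word for $w$ gives a path in $J$ from $g$ to $g\hat w\in\Loc(g,\lambda)$.

(2) Let $\lambda'=\lambda-\xi$, where $\xi\in C$ is small and generic, so that $\lambda'$ has empty type. Then $0\le h_g(\lambda')\le h_g(\lambda)=0$. Choose $w$ with $\lambda,\lambda'\in wC$. The function $h_{g\hat w}$ vanishes at the interior point $w^{-1}\lambda'$ of $C$, so $\Supp(f^{g\hat w})=\{0\}$. Thus $g\hat w\in J\cap\Loc(g,\lambda)$.
\end{proof}

The next proposition is the passage from local to global.

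\begin{proposition}\label{prop:constant}
For every $g\in I$, the function $\kappa(g,\cdot)$ is constant on $Z_g$.
\end{proposition}

\begin{proof}
It suffices to show that it is locally constant. By Lemma \ref{lem:local} (3), we only need to prove that $\kappa(g,\lambda)\ne\varnothing$ implies $\kappa(g,\lambda')\ne\varnothing$ for all $\lambda'\in Z_g$ close to $\lambda$. By Lemma \ref{lem:easy} (2) we may assume $r>0$. We argue by induction on the cardinality of the type $T$ of $\lambda$, for all $g$ at once.

By Lemma \ref{lem:local} (2) and (3), we may replace $g$ by some $g\hat w$ and suppose that $\lambda\in C$ and $\lambda'\in O_T$. Then $gA_T$ meets $J$. By Lemmas \ref{lem:join} (2) and \ref{lem:height}, there is $p\in A_T^+$ such that $gp\in J$. So it is enough to establish the following claim.

\medskip
\emph{If $g\in I$, $p\in A_T^+$ and $gp\in J$, then $\kappa(g,\xi)\ne\varnothing$ for all $\xi\in Z_g\cap O_T$.}
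\medskip

We use a second induction, on the length of $p$. If $g\in J$ we apply Lemma \ref{lem:easy} (1). So we may suppose that $\mu(g)=r$ and that $p$ begins with $\sigma_s$, for some $s\in T$. Let us call $\xi\in Z_g\cap O_T$ \emph{good} if $\kappa(g,\xi)\ne\varnothing$. We have two criteria.
\begin{enumerate}
\item[(a)] If $\sigma_t$ is a prefix of $p$ and $\xi(\alpha_t)\ge0$, then $\xi$ is good. Indeed $t\xi\in Z_{g\sigma_t}\cap O_T$ by \eqref{eq:fold}, and we conclude by the second induction and Lemma \ref{lem:local} (1).
\item[(b)] If a segment in $Z_g\cap O_T$ contains no $W_T$-fixed point and one of its ends is good, then so is the other. This follows from the first induction.
\end{enumerate}

Let $\xi\in Z_g\cap O_T$. By (a) we may assume $\xi(\alpha_s)<0$. Then $s\xi\in Z_g\cap O_T$ by \eqref{eq:fold}, and $s\xi$ is good by (a). By (b) we may assume that the segment $[\xi,s\xi]$ contains a $W_T$-fixed point $o$, which must be its midpoint. Then $o\in C$, and $\xi=o-\eps\alpha_s^\vee$ with $\eps>0$. The function $h_g$ is equal to $r$ on this segment.

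We first show that $p$ is not a power of $\sigma_s$. Let $g'\in I$ satisfy $g'\sigma_s\in I$ and $\mu(g')=h_{g'}(\xi)=r$. By \eqref{eq:fold} we have $h_{g'}(s\xi)=r$, and $h_{g'\sigma_s}$ coincides with $h_{g'}\circ s$ near $\xi$. So $\xi$ is a local minimum of $h_{g'\sigma_s}$ on $K$, hence a global one by convexity. Thus $\mu(g'\sigma_s)=h_{g'\sigma_s}(\xi)=r$. Starting from $g'=g$, we see that every element $g\sigma_s^l\in I$ with $l\geq 0$ has height $r$, whereas $\mu(gp)<r$.

Therefore $p$ begins with $\sigma_s^l\sigma_t$, where $l\ge1$ and $t\in T\setminus\{s\}$. If $m_{st}=2$, then $\sigma_t$ is a prefix of $p$ and $\xi(\alpha_t)=0$, so $\xi$ is good by (a). Suppose that $m_{st}\ge3$, and let $\xi_1=o+\eps_1\alpha_s^\vee$ with $\eps_1>0$ small. We have $\xi_1(\alpha_t)<0$, so Proposition \ref{prop:flat}, applied to $f^g$, shows that
$$t\xi_1=o+\eps_1\bigl(\alpha_s^\vee+2\cos(\pi/m_{st})\,\alpha_t^\vee\bigr)$$
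belongs to $Z_g\cap O_T$. The segments $[s\xi,t\xi_1]$ and $[t\xi_1,\xi]$ lie in the plane $o+\R\alpha_s^\vee+\R\alpha_t^\vee$. They avoid $o$, which is the only $W_T$-fixed point of this plane. Applying (b) twice, we find that $\xi$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:connected}]
Every path in $A$ lies in $I_b(f)$ for $b$ large enough. By descending induction on $b$, it suffices to prove that two elements of $I_{b-1}(f)$ which are joined by a path in $I$ are joined by a path in $I_{b-1}(f)$.

By Lemma \ref{lem:height}, we can choose a path $g_0,\dots,g_l$ in $I$ between these elements for which $r=\max_k\mu(g_k)$ is minimal. We use the above notation for this value of $r$. Each $Z_{g_k}$ is nonempty, and $\kappa(g_k,\cdot)$ has a constant value $\kappa_k$ on it.

Consider an edge $\{g,g\sigma_s\}$ of the path. By \eqref{eq:fold}, there is $\lambda\in Z_g$ with $\lambda(\alpha_s)\ge0$, and $s\lambda\in Z_{g\sigma_s}$. By Lemma \ref{lem:local} (1) we have $\kappa(g,\lambda)=\kappa(g\sigma_s,s\lambda)$. Hence all the $\kappa_k$ are equal.

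The support functions of $g_0$ and $g_l$ vanish identically, and both elements lie in $J$. Taking $\lambda\in K\cap C$, we see that $\kappa_0$ and $\kappa_l$ are the components of $g_0$ and $g_l$. So these elements are joined by a path in $J$. If $r>0$ this contradicts the minimality of $r$. Therefore $r=0$ and $J=I_{b-1}(f)$.
\end{proof}

\section{Proofs of the main theorems}\label{sect:proofs}

We first treat the Coxeter systems with finite labels, and then reduce the general case to this one.

\subsection{Finite labels}

\begin{proposition}\label{prop:faithful}
If all the $m_{st}$ are finite, then $A$ acts faithfully on $R$. Hence $P$ is left-orderable.
\end{proposition}

\begin{proof}
Let $f(u)$ be the sum, over all vertices $i$, of the coefficient of $e_i$ in $u_0$. Let $I=I_0(f)$ and $A^-=(A^+)^{-1}$. We have $1\in I$, so $A^-\subset I$. By \eqref{eq:up}, no generator $\sigma_s$ belongs to $I$.

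We claim that $g\in A^-$ and $g\sigma_s\in I$ imply $g\sigma_s\in A^-$. We use induction on the length of $g^{-1}$. Necessarily $g\ne1$, so $g\sigma_t\in A^-$ for some $t$, and we may assume $t\ne s$. Since $I$ is closed, it contains the elements
$$g\sigma_t,\quad g\sigma_t\sigma_s,\quad g\sigma_t\sigma_s\sigma_t,\quad\dots,\quad g(\sigma_s\vee\sigma_t).$$
By the induction hypothesis, applied to each of them in turn, they all lie in $A^-$. As $\sigma_s$ is a prefix of $\sigma_s\vee\sigma_t$, we get $g\sigma_s\in A^-$.

Thus $A^-$ is a connected component of $I$, and $I=A^-$ by Theorem \ref{theo:connected}. If $g$ acts trivially, then both $g$ and $g^{-1}$ belong to $I=A^-$, which forces $g=1$. The last assertion follows from Proposition \ref{prop:image}.
\end{proof}

\subsection{General Artin groups}

For $X\subset S$, the group $P_X=P\cap A_X$ is the pure Artin group of $(W_X,X)$. There is a homomorphism $r_X:P\to P_X$ which is the identity on $P_X$ \cite[Section 2]{GP}. In terms of hyperplane complements, it forgets the hyperplanes which do not belong to $W_X$.

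\begin{proposition}\label{prop:pure}
For every Coxeter system of finite rank, the group $P$ is left-orderable.
\end{proposition}

\begin{proof}
We use induction on $|S|$. By Proposition \ref{prop:faithful}, we may assume that $m_{st}=\infty$ for some $s,t$. Let $X=S\setminus\{s\}$ and $Y=S\setminus\{t\}$, so that $A=A_X*_{A_{X\cap Y}}A_Y$. Consider the homomorphism
$$P\longrightarrow\prod_{g\in A}(P_X\times P_Y),\qquad p\longmapsto\bigl(r_X(g^{-1}pg),\,r_Y(g^{-1}pg)\bigr)_{g\in A}.$$
Its target is left-orderable by induction. Its kernel intersects trivially every conjugate of $A_X$ and of $A_Y$. So this kernel acts freely on the Bass--Serre tree, and is a free group. We conclude by Lemma \ref{lem:lex}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main:LO} and \ref{main:positive}]
For finite $S$, combine Propositions \ref{prop:reduction} and \ref{prop:pure}. For arbitrary $S$, every finitely generated subgroup of $A$ lies in some $A_X$ with $X$ finite, and is therefore left-orderable.
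\end{proof}

\subsection{Complex braid groups}

\begin{corollary}
Let $W$ be an irreducible complex reflection group other than $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$. Then its braid group $B$ is left-orderable.
\end{corollary}

\begin{proof}
We go through the Shephard--Todd classification, using the descriptions of \cite{BMR}. If $W$ is real, or is one of $G_{25}$, $G_{26}$, $G_{32}$, then $B$ is an Artin group. If $W=G(de,e,n)$ with $d>1$, then $B$ is a subgroup of the Artin group of type $B_n$. If $W=G_{31}$, then $B$ is the centralizer of a periodic element in the Artin group of type $E_8$ \cite[Theorem 12.4]{BESSIS}. In all these cases Theorem \ref{main:LO} applies.

If $W$ has rank $2$, the discriminant is a fibration of the space of regular orbits over $\C^*$, whose fibre is a smooth affine curve. If $W=G(e,e,n)$, this space consists of the pairs formed by a set of $n$ distinct complex numbers $y_k$ and an $e$-th root of their product. It fibres over the space of such sets modulo translation, the fibre being the smooth affine curve $z^e=\prod_k(y_k+c)$. So $B$ is an extension of $\Z$, respectively of a classical braid group, with free kernel, and Lemma \ref{lem:lex} applies.
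\end{proof}

Our arguments do not decide the five remaining cases.

\end{document}
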